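\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmlower}{Theorem~\ref{thm:lower}}
\newtheorem*{thmupper}{Theorem~\ref{thm:upper}}
\newtheorem*{corasymp}{Corollary~\ref{cor:asymp}}
\newtheorem*{thmcircle}{Theorem~\ref{thm:circle}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\rg}{\operatorname{rg}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Genus bounds in aspherical 4-manifolds]{Twisted signatures give asymptotically sharp genus bounds in aspherical 4-manifolds}
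\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minimal genus, locally flat surface, adjunction inequality, twisted signature, aspherical 4-manifold}

\begin{abstract}
We study locally flat surfaces in closed aspherical 4-manifolds whose fundamental group is residually finite and good in the sense of Serre. We show that the minimal genus of every homology class $\s$ equals $\frac14|\s\cdot\s|$ up to an error which is at most linear in $\s$. The upper bound holds in every closed oriented 4-manifold. As an application, the adjunction inequality for circle bundles over aspherical 3-manifolds fails topologically whenever $b_2>0$, and the optimal coefficient of the self-intersection term is exactly one half of the smooth one.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed, connected, oriented topological 4-manifold and let $\s\in H_2(X;\Z)$. By a \emph{surface} in $X$ we mean a closed, oriented, locally flat embedded surface, which need not be connected. The \emph{topological minimal genus} of $\s$ is
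\[ g_X(\s)=\min\{\operatorname{genus}(\Sigma)\mid \Sigma\subset X \text{ a connected surface with } [\Sigma]=\s\}. \]
For a surface $\Sigma$ with components $\Sigma_i$ we also use the complexity $\chi_-(\Sigma)=\sum_i\max\{-\chi(\Sigma_i),0\}$.

The minimal genus problem asks for the function $g_X$. Rokhlin \cite{Ro71} and Hsiang and Szczarba \cite{HS71} obtained lower bounds for divisible classes from branched covers. Lee and Wilczy\'nski showed that for simply connected manifolds these signatures tell the whole story, at least if one asks for a cyclic group of the complement.

\begin{theorem}\cite{LW97}\label{thm:lw}
Let $X$ be simply connected, let $\s\neq0$ have divisibility $d$, and let $g>0$. Then $\s$ is represented by a connected surface of genus $g$ whose complement has cyclic fundamental group if and only if
\[ b_2(X)+2g\ \ge\ \max_{0\le j<d}\Big|\sign(X)-\frac{2j(d-j)}{d^2}\,\s\cdot\s\Big|. \]
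\end{theorem}

In particular every primitive class in a simply connected 4-manifold is represented by a torus. Much less is known when $\pi_1(X)$ is infinite. The classical lower bounds still say nothing about primitive classes, and topological surgery is not known to work for general fundamental groups.

The smooth problem is better understood for some aspherical manifolds. Let $p\colon X\to N$ be a circle bundle over a closed 3-manifold. Kronheimer \cite{Kr99} (for products), Friedl and Vidussi \cite{FV14} and Nagel \cite{Na16} proved that for most aspherical $N$, including all hyperbolic ones, a \emph{smooth} surface $\Sigma$ representing $\s$ satisfies the adjunction inequality
\begin{equation}\label{eq:adj}
\chi_-(\Sigma)\ \ge\ |\s\cdot\s|+\|p_*\s\|_T,
\end{equation}
where $\|-\|_T$ is the Thurston norm of $N$. The proofs use gauge theory. How much of \eqref{eq:adj} survives for locally flat surfaces?

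In this paper we determine $g_X$ up to a linear error for a large class of aspherical manifolds, which contains all these circle bundles. Good groups and the rank gradient $\rg$ are recalled in Section~\ref{sec:groups}. We write $\|-\|$ for a word norm on $H_2(X;\Z)$.

\begin{thmlower}[{\bf Main Theorem 1}]
Let $X$ be an aspherical 4-manifold such that $\pi=\pi_1(X)$ is residually finite and good. Then every surface $\Sigma$ representing a class $\s$ satisfies
\[ \chi_-(\Sigma)\ \ge\ \big|\tfrac12\,\s\cdot\s-\sign(X)\big|-\chi(X)-2\rg(\pi). \]
\end{thmlower}

No divisibility of $\s$ is assumed. The matching upper bound needs no hypothesis on the fundamental group.

\begin{thmupper}[{\bf Main Theorem 2}]
For every 4-manifold $X$ there is a constant $C$ such that
\[ g_X(\s)\ \le\ \tfrac14|\s\cdot\s|+C\|\s\| \]
for all $\s\in H_2(X;\Z)$.
\end{thmupper}

\begin{corasymp}
\mbox{}
\begin{enumerate}
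\item If $X$ is as in Main Theorem 1, then $g_X(\s)=\frac14|\s\cdot\s|+O(\|\s\|)$.
\item For every $X$ and every $\s$ we have $\lim_{n\to\infty}g_X(n\s)/n^2=\frac14|\s\cdot\s|$.
\end{enumerate}
\end{corasymp}

The second part extends the asymptotic content of Theorem~\ref{thm:lw} to arbitrary fundamental groups. For circle bundles we obtain the following answer to the question above.

\begin{thmcircle}
Let $p\colon X\to N$ be an oriented circle bundle over a closed, oriented, aspherical 3-manifold. Then every surface $\Sigma$ representing a class $\s$ satisfies
\[ \chi_-(\Sigma)\ \ge\ \max\big\{\tfrac12|\s\cdot\s|,\ \|p_*\s\|_T\big\}. \]
If $b_2(X)>0$, then $\frac12$ cannot be replaced by any larger constant. In particular \eqref{eq:adj} fails for locally flat surfaces in $X$.
\end{thmcircle}

For example, a class in the 4-torus with $\s\cdot\s\ne0$ has smooth minimal genus $1+\frac12|\s\cdot\s|$. We will see that its topological minimal genus satisfies
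\[ 1+\tfrac14|\s\cdot\s|\ \le\ g_{T^4}(\s)\ \le\ \tfrac14|\s\cdot\s|+C\sqrt{|\s\cdot\s|}. \]
Our results do not give the exact value of $g_X(\s)$. The Thurston norm shows that a linear term does occur in general, and we do not compute it.

The proof of Main Theorem 1 applies Rokhlin's argument, with the Betti number estimates of Gilmer \cite{Gi81}, in finite covers where $\s$ becomes divisible. Finite covers were used to improve smooth genus bounds in \cite{FV14,Na16}.

For Main Theorem 2 we follow Rudolph \cite{Ru84} in lowering the genus inside a 4-ball, where Freedman's theory is available. This leads to sums of torus knots. The topological four-genus of torus knots was studied in \cite{BFLL18,Mc21,BBL20}, and the last of these papers bounds its asymptotic ratio to the smooth four-genus by $\frac{14}{27}$. We need the ratio $\frac12$, and we need it for sums with mixed signs. The necessary estimate is Theorem~\ref{thm:torus}. Its closest precursor is Livingston's computation of the rank of fourfold multiples in the Witt group of $\Q(t)$ \cite{Liv11} (see also \cite{BF14}). To obtain surfaces one has to work over $\Z[t^{\pm1}]$, where we control the number of generators of the Alexander module and then apply a theorem of Feller and Lewark \cite{FL24}.

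\medskip
{\bf Outline of the paper:} Section~\ref{sec:twisted} recalls twisted signatures and the group theory that we need. We prove Main Theorem 1 in Section~\ref{sec:lower}. In Section~\ref{sec:upper} we deduce Main Theorem 2 from Theorem~\ref{thm:torus}. Section~\ref{sec:examples} contains examples, and Theorem~\ref{thm:torus} is proved in Section~\ref{sec:knots}.

\medskip
{\bf Notations and conventions:} A 4-manifold is closed, connected, oriented and topological. The word ``good'' always refers to Serre's notion and never to Freedman's. For a knot $K$ we denote by $-K$ its reversed mirror image, by $nK$ the connected sum of $n$ copies of $K$, and by $g_4(K)$ its topological four-genus. The minimal number of generators of a group $G$ is $\rk(G)$. We put $\La=\Z[t^{\pm1}]$, with the involution $\bar t=t^{-1}$, and write $A^*$ for the conjugate transpose of a matrix $A$.

\section{Twisted signatures}\label{sec:twisted}

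\subsection{Twisted Betti numbers and signatures}
Let $d$ be a power of a prime $p$ and let $\omega=e^{2\pi i/d}$. Let $W$ be a compact connected manifold and $\varphi\colon H_1(W;\Z)\to\Z/d$ a homomorphism. For $0<j<d$ let $b_i^{(j)}(W)$ be the dimension of the $i$-th homology of $W$ with coefficients in $\C$, twisted by the character $\omega^{j\varphi}$. The following lemma is well known (cf.\ \cite{Gi81}).

\begin{lemma}\label{lem:betti}
We have $b_i^{(j)}(W)\le b_i(W;\F_p)$.
\end{lemma}

\begin{proof}
Replace $W$ by a homotopy equivalent finite complex. The twisted boundary matrices have entries in $\Z[\omega]$. Modulo $1-\omega$ they become the untwisted boundary matrices over $\Z[\omega]/(1-\omega)=\F_p$, and this reduction cannot increase ranks.
\end{proof}

Now let $\Sigma\subset X$ be a nonempty surface whose class $\s$ vanishes in $H_2(X;\Z/d)$. By \cite[Section 9.3]{FQ90} it has a normal bundle. Let $W$ be its exterior. The Thom class in $H^2(X,W;\Z/d)$ maps to zero in $H^2(X;\Z/d)$. Hence there is a homomorphism $\varphi\colon H_1(W;\Z)\to\Z/d$ which sends every oriented meridian to $1$. It defines a $d$-fold cyclic cover $Y\to X$ branched along $\Sigma$.

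The deck group splits $H_2(Y;\C)$ into eigenspaces $E_0,\dots,E_{d-1}$. The $G$-signature theorem shows that the Hermitian intersection form on $E_j$ has signature
\begin{equation}\label{eq:gsig}
\sign(E_j)=\sign(X)-\frac{2j(d-j)}{d^2}\,\s\cdot\s .
\end{equation}
See \cite{Ro71} and \cite[Lemma 2.1]{CG78} for this formula, and \cite[Chapter 14B]{Wa99} for its validity for semifree topological actions whose fixed set has an equivariant normal bundle.

On the neighborhood of the branch locus the deck action extends to a circle action. It is therefore trivial on the homology of this neighborhood and of its boundary. So for $0<j<d$ the twisted homology of $\partial W$ vanishes, and the Mayer--Vietoris sequence gives $\dim E_j=b_2^{(j)}(W)$.

\subsection{Good groups and rank gradient}\label{sec:groups}
A group $\pi$ is \emph{good} if the map to its profinite completion induces isomorphisms on cohomology with all finite coefficient modules. We use only the following consequence: every class in $H^2(\pi;\F_2)$ is pulled back from a finite quotient, and hence vanishes on a normal subgroup of finite index.

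The \emph{rank gradient} of a finitely generated group $\pi$ is
\[ \rg(\pi)=\inf_H\frac{\rk(H)-1}{[\pi:H]}, \]
where $H$ runs over the subgroups of finite index. By Schreier's formula the fraction does not increase when $H$ is replaced by a subgroup of finite index.

\section{Twisted signatures as lower bounds on the genus}\label{sec:lower}

We first record Rokhlin's inequality in a form which allows disconnected surfaces and arbitrary first homology.

\begin{proposition}\label{prop:rokhlin}
Let $d$ be a power of the prime $p$. Let $\Sigma\subset X$ be a surface with $c$ components whose class $\s$ vanishes in $H_2(X;\Z/d)$. Then for $0<j<d$,
\[ \Big|\sign(X)-\frac{2j(d-j)}{d^2}\,\s\cdot\s\Big|\ \le\ \chi(X)-\chi(\Sigma)+2b_1(X;\F_p)+2c. \]
\end{proposition}

\begin{proof}
If $\Sigma$ is empty this follows from $|\sign(X)|\le b_2(X)$. Otherwise let $W$ and $\varphi$ be as above. The character is nontrivial and $\partial W\neq\emptyset$, so $b_0^{(j)}(W)=b_4^{(j)}(W)=0$. Since $\partial W$ is acyclic, duality and complex conjugation give $b_3^{(j)}(W)=b_1^{(j)}(W)$. Therefore
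\[ \dim E_j=\chi(W)+2b_1^{(j)}(W)\le\chi(X)-\chi(\Sigma)+2b_1(W;\F_p) \]
by Lemma~\ref{lem:betti}. As $H_2(X,W;\F_p)\cong\F_p^c$, we have $b_1(W;\F_p)\le b_1(X;\F_p)+c$. Now use \eqref{eq:gsig} and $|\sign(E_j)|\le\dim E_j$.
\end{proof}

\begin{theorem}[{\bf Main Theorem 1}]\label{thm:lower}
Let $X$ be an aspherical 4-manifold such that $\pi=\pi_1(X)$ is residually finite and good. Then every surface $\Sigma$ representing a class $\s$ satisfies
\[ \chi_-(\Sigma)\ \ge\ \big|\tfrac12\,\s\cdot\s-\sign(X)\big|-\chi(X)-2\rg(\pi). \]
\end{theorem}

\begin{proof}
A component of $\Sigma$ whose fundamental group has trivial image in $\pi$ is null-homotopic. Discarding such components does not change $\s$ and does not increase $\chi_-$. So we may assume that each of the $c\ge 0$ components carries a loop $\gamma_i$ which is nontrivial in $\pi$. Then $\chi_-(\Sigma)=-\chi(\Sigma)$. The group $\pi$ is infinite and torsion-free, so each $\gamma_i$ has infinite order.

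Let $\delta>0$. There is a normal subgroup $H\subset\pi$ of finite index $D$ such that
\begin{enumerate}
\item $\rk(H)\le(\rg(\pi)+\delta)D+1$,
\item the mod 2 Poincar\'e dual of $\s$, viewed in $H^2(X;\F_2)=H^2(\pi;\F_2)$, vanishes on $H$,
\item $D\ge1/\delta$, and each $\gamma_i$ has order at least $1/\delta$ in $\pi/H$.
\end{enumerate}
Indeed, the three conditions can be met separately, by the definition of $\rg$, by goodness and by residual finiteness. Each of them passes to smaller normal subgroups of finite index, so we can take an intersection.

Let $X'\to X$ be the cover corresponding to $H$, and let $\Sigma'$ be the preimage of $\Sigma$. By (2) its class vanishes in $H_2(X';\F_2)$. By (3) it has at most $\delta cD$ components. Euler characteristics, the signature and the self-intersection number are all multiplied by $D$ (for the signature of topological manifolds see \cite{Sc70}). Also $b_1(X';\F_2)\le\rk(H)$. Proposition~\ref{prop:rokhlin} with $d=2$ and $j=1$ now gives
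\[ D\big|\sign(X)-\tfrac12\s\cdot\s\big|\le D\chi(X)+D\chi_-(\Sigma)+2(\rg(\pi)+\delta)D+2+2\delta cD. \]
Divide by $D$ and let $\delta$ tend to zero.
\end{proof}

\section{Construction of surfaces of small genus}\label{sec:upper}

We write $T(p,q)$ for the positive torus link. The construction rests on the following theorem, which is proved in Section~\ref{sec:knots}.

\begin{theorem}\label{thm:torus}
There is a universal constant $C_0$ with the following property. Let $K=\#_{i=1}^r\,\e_iT(p_i,q_i)$, where $\e_i=\pm1$ and $p_i,q_i$ are coprime positive integers. Then
\[ g_4(4K)\ \le\ \Big|\sum_{i=1}^r\e_ip_iq_i\Big|+C_0\sum_{i=1}^r(p_i+q_i). \]
\end{theorem}

The factor $4$ costs us little, because a torus link can be cut into four equal pieces with few oriented saddle moves. This is a simple case of Baader's scissor equivalence \cite{Ba12}.

\begin{lemma}\label{lem:cut}
Let $n\ge2$ and $k=\lfloor n/2\rfloor$. Then $T(n,n)$ can be turned into the knot $4T(k,k+1)$ by at most $7n$ oriented saddle moves.
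\end{lemma}

\begin{proof}
We use two facts about closed braids. Inserting or deleting a letter is one saddle move. The closure of a product $\beta\beta'$ of $k$-strand braids can be turned into the split union of the closures of $\beta$ and $\beta'$ by $k$ saddle moves.

The link $T(n,n)$ is the closure of $(\tau_1\cdots\tau_{n-1})^n$, where the $\tau_i$ are the standard generators. Delete all letters $\tau_k$, and if $n$ is odd also all letters $\tau_{2k}$. After these at most $2n$ moves we have the split union of two copies of $T(k,n)$ and at most one unknot. Inserting at most $2k$ letters into each copy turns it into $T(k,2k+2)$. With $k$ further moves each copy splits into two copies of $T(k,k+1)$. At most four moves then form the connected sum of all components. The total is at most $2n+6k+4\le7n$.
\end{proof}

\begin{theorem}[{\bf Main Theorem 2}]\label{thm:upper}
For every 4-manifold $X$ there is a constant $C$ such that
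\[ g_X(\s)\ \le\ \tfrac14|\s\cdot\s|+C\|\s\| \]
for all $\s\in H_2(X;\Z)$.
\end{theorem}

\begin{proof}
We begin with choices which do not depend on $\s$. The complement of a point in $X$ is smoothable \cite[Section 8.2]{FQ90} and carries all of $H_2(X;\Z)$. In it we choose smooth connected surfaces $S_1,\dots,S_b$ representing the symmetric generating set which defines $\|-\|$. We arrange that they are pairwise transverse and without triple points.

Around each point $P\in S_i\cap S_j$, $i\ne j$, choose coordinates $(z,w)\in\C^2$ in which $S_i$ and $S_j$ are the two axes, with their complex orientations. Let $\e_P=\pm1$ be the sign of this chart with respect to the orientation of $X$. Choose tubular neighborhoods of the $S_i$ which are standard in these charts.

Next choose a section $v_i$ of the normal bundle of each $S_i$ with transverse zeros. Near a point $P\in S_i\cap S_j$ we require $v_i$ to be given by $w=z$ and $v_j$ by $z=w$. Near every other zero $P$ of $v_i$ we may assume that there is a chart in which $S_i$ is the oriented $z$-axis and $v_i$ is given by $w=z$. Again let $\e_P$ be the sign of the chart. Let $\mathcal P$ be the finite set of all zeros of all $v_i$. Then
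\begin{equation}\label{eq:signs}
S_i\cdot S_j=\sum_{P\in\mathcal P\cap S_i\cap S_j}\e_P\qquad\text{for all $i,j$, including $i=j$.}
\end{equation}

Now let $\s\neq0$, and write $\s=\sum a_i[S_i]$ with $a_i\ge0$ and $\sum a_i=\|\s\|$. In the rest of the proof the implied constants depend only on the choices above. For small $\delta>0$ consider the graphs of the sections $l\delta v_i$ with $1\le l\le a_i$. We call these $\|\s\|$ surfaces \emph{sheets}. Their sum represents $\s$, and they meet only at points of $\mathcal P$.

In the chart at $P$ the sheets are $n_P$ distinct complex lines through the origin, where $n_P$ is the sum of the $a_i$ with $P\in S_i$. So the link of $P$ is $T(n_P,n_P)$ if $\e_P=1$, and it is the mirror image if $\e_P=-1$. By \eqref{eq:signs},
\begin{equation}\label{eq:square}
\s\cdot\s=\sum_{P\in\mathcal P}\e_Pn_P^2 .
\end{equation}

Let $\mathcal P'$ be the set of points with $n_P\ge2$. If it is empty, then the sheets are disjoint, and tubing them together gives a surface of genus $O(\|\s\|)$. Otherwise take small balls around the points of $\mathcal P'$, and join them by thickened arcs which miss the sheets to obtain a single ball $B$. Outside $B$ the sheets form an embedded surface $\Sigma_0$ with $\|\s\|$ components and $|\chi(\Sigma_0)|=O(\|\s\|)$. It meets $\partial B$ in the split union $L$ of the links of the points of $\mathcal P'$.

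Put $k_P=\lfloor n_P/2\rfloor$ and
\[ K=\#_{P\in\mathcal P'}\ \e_P\,T(k_P,k_P+1). \]
By Lemma~\ref{lem:cut}, $O(\|\s\|)$ saddle moves turn $L$ into $4K$. By Theorem~\ref{thm:torus} and \eqref{eq:square},
\[ g_4(4K)\le\Big|\sum_{P\in\mathcal P'}\e_Pk_P(k_P+1)\Big|+O(\|\s\|)=\tfrac14|\s\cdot\s|+O(\|\s\|). \]

Close up $\Sigma_0$ inside $B$ by the trace of the saddle moves, followed by a locally flat surface of genus $g_4(4K)$ bounding $4K$. The resulting surface agrees with the sum of the sheets outside a ball, so it represents $\s$. It has at most $\|\s\|$ components, and its Euler characteristic is $-2g_4(4K)+O(\|\s\|)$. Tubing its components together, we get a connected surface of genus $g_4(4K)+O(\|\s\|)$.
\end{proof}

\begin{corollary}\label{cor:asymp}
\mbox{}
\begin{enumerate}
\item If $X$ is as in Main Theorem 1, then $g_X(\s)=\frac14|\s\cdot\s|+O(\|\s\|)$.
\item For every $X$ and every $\s$ we have $\lim_{n\to\infty}g_X(n\s)/n^2=\frac14|\s\cdot\s|$.
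\end{enumerate}
\end{corollary}

\begin{proof}
Both upper bounds follow from Theorem~\ref{thm:upper}. A connected surface of genus $g$ has $\chi_-\le2g$, so Theorem~\ref{thm:lower} gives the lower bound in (1). For (2) apply Proposition~\ref{prop:rokhlin} to a connected surface representing $n\s$, with $d$ the largest prime power dividing $n$ and $j=\lfloor d/2\rfloor$. As $n\to\infty$ we have $d\to\infty$, and hence $2j(d-j)/d^2\to\frac12$.
\end{proof}

\section{Examples}\label{sec:examples}

We apply the main theorems to fiber bundles. The following standard lemma verifies the hypotheses.

\begin{lemma}\label{lem:extension}
Let $1\to F\to\pi\to G\to1$ be exact, where $F$ and $G$ are infinite, residually finite, good groups with finite classifying spaces. Then $\pi$ is residually finite and good, and $\rg(\pi)=0$.
\end{lemma}

\begin{proof}
By \cite[I.2.6, Exercise 2]{Se97} the group $\pi$ is good, and the profinite completion of $F$ injects into that of $\pi$. Hence $\pi$ is residually finite. Let $H\subset\pi$ have finite index. Let $i$ be the index of its image in $G$, and let $j=[F:F\cap H]$. Then $[\pi:H]=ij$ and $\rk(H)\le i\rk(G)+j\rk(F)$. By residual finiteness we can make $i$ and $j$ arbitrarily large at the same time.
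\end{proof}

\subsection{Circle bundles over 3-manifolds}

\begin{theorem}\label{thm:circle}
Let $p\colon X\to N$ be an oriented circle bundle over a closed, oriented, aspherical 3-manifold. Then every surface $\Sigma$ representing a class $\s$ satisfies
\[ \chi_-(\Sigma)\ \ge\ \max\big\{\tfrac12|\s\cdot\s|,\ \|p_*\s\|_T\big\}. \]
If $b_2(X)>0$, then $\frac12$ cannot be replaced by any larger constant. In particular \eqref{eq:adj} fails for locally flat surfaces in $X$.
\end{theorem}

\begin{proof}
Fundamental groups of closed 3-manifolds are residually finite and good; see \cite{AFW15} for these consequences of geometrization and of the work of Agol and Wise. The manifold $X$ is aspherical, and Lemma~\ref{lem:extension} applies with $F=\Z$. We have $\chi(X)=0$, and $\sign(X)=0$ because $X$ bounds a disk bundle. So Theorem~\ref{thm:lower} gives $\chi_-(\Sigma)\ge\frac12|\s\cdot\s|$.

The map $p|_\Sigma$ is a singular surface in $N$ representing $p_*\s$. Gabai \cite[Corollary 6.18]{Ga83} showed that singular surfaces cannot have smaller complexity than the Thurston norm. Hence $\chi_-(\Sigma)\ge\|p_*\s\|_T$.

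If $b_2(X)>0$, then there is a class with $\s\cdot\s\ne0$. By Theorem~\ref{thm:upper} the class $n\s$ is represented by a surface with $\chi_-\le\frac12|n\s\cdot n\s|+O(n)$. This proves the remaining claims.
\end{proof}

Note that the maximum in the theorem is at least one third of the right hand side of \eqref{eq:adj}. Note also that in $S^1\times N$ the classes coming from $N$ have square zero, while their genus is at least half their Thurston norm. So the linear term in Main Theorem 2 cannot be dropped.

\subsection{The 4-torus}
Let $\s\in H_2(T^4;\Z)$ with $\s\cdot\s\ne0$. For a suitable orientation and complex structure, $\s$ is represented by a smooth complex curve. Its genus is $1+\frac12|\s\cdot\s|$, and by \cite{MST96} this is the smooth minimal genus.

\begin{proposition}
There is a constant $C$ such that every $\s\in H_2(T^4;\Z)$ with $\s\cdot\s\neq0$ satisfies
\[ 1+\tfrac14|\s\cdot\s|\ \le\ g_{T^4}(\s)\ \le\ \tfrac14|\s\cdot\s|+C\sqrt{|\s\cdot\s|}. \]
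In particular the ratio of the topological to the smooth minimal genus tends to $\frac12$ as $|\s\cdot\s|\to\infty$.
\end{proposition}

\begin{proof}
The lower bound follows from Theorem~\ref{thm:circle}. For the upper bound identify $H_2(T^4;\Z)$ with $\bigwedge^2\Z^4$, and use the word norm of the basis $e_{ij}=e_i\wedge e_j$. Let $d$ be the divisibility of $\s$ and write $|\s\cdot\s|=2d^2m$. By the normal form for alternating integer matrices, $d$ and $m$ determine the orbit of $\s$ under $\mathrm{GL}_4(\Z)$, and $g_{T^4}$ is constant on orbits. With $a=\lfloor\sqrt m\rfloor$, the orbit contains
\[ d\big(a\,e_{12}+a\,e_{34}+e_{14}+(m-a^2)\,e_{23}\big). \]
This class has word norm at most $d(4a+1)\le5\sqrt{|\s\cdot\s|}$. Now apply Theorem~\ref{thm:upper}.
\end{proof}

\subsection{Surface bundles and projective surfaces}
Let $X$ be a bundle whose base and fiber are closed oriented surfaces of positive genus. Surface groups are residually finite and good. By Lemma~\ref{lem:extension} and Theorem~\ref{thm:lower},
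\[ \chi_-(\Sigma)\ge\big|\tfrac12\s\cdot\s-\sign(X)\big|-\chi(X) \]
for every surface $\Sigma$ representing $\s$, and $g_X(\s)=\frac14|\s\cdot\s|+O(\|\s\|)$.

Finally let $X$ be any smooth complex projective surface and $\s$ the class of a hyperplane section. By \cite{MST96} the smooth minimal genus of $n\s$ is $\frac12n^2\,\s\cdot\s+O(n)$. Corollary~\ref{cor:asymp} shows that the topological minimal genus is asymptotically half of this, whatever the fundamental group of $X$.

\section{Signature functions and the four-genus of sums of torus knots}\label{sec:knots}

In this section we prove Theorem~\ref{thm:torus}. We will construct a knot $J$ which has the same signature function as $K$, which has nearly the smallest unknotting number that this function allows, and whose Alexander module has few generators. Then $4(K\#-J)$ is algebraically slice, and we show that having few generators forces its four-genus to be small.

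\subsection{Algebraically slice knots}
Let $H$ be the Alexander module of a knot $K$, and let $\Bl\colon H\times H\to\Q(t)/\La$ be the Blanchfield pairing. It is nonsingular and Hermitian, and we take it to be conjugate linear in the first variable. A Hermitian $n\times n$ matrix $B$ over $\La$ \emph{presents} $\Bl$ if $\Bl$ is isometric to the pairing $(u,v)\mapsto u^*B^{-1}v$ on $\La^n/B\La^n$. The following result relies on Freedman's theorem that knots with trivial Alexander polynomial are topologically slice.

\begin{theorem}\cite[Theorem 1.1]{FL24}\label{thm:fl}
If the Blanchfield pairing of $K$ is presented by a Hermitian $2g\times2g$ matrix $B(t)$ over $\La$ such that $B(1)$ has signature zero, then $g_4(K)\le g$.
\end{theorem}

\begin{lemma}\label{lem:algslice}
If $K$ is algebraically slice and its Alexander module is generated by $r$ elements, then $g_4(K)\le r$.
\end{lemma}

\begin{proof}
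Since $K$ is algebraically slice, there is a submodule $M\subset H$ with $M=M^\perp$ \cite{Ke75}. Choose a surjection $\xi\colon\La^r\to H$, and a Hermitian matrix $Z$ over $\Q(t)$ with
\[ \Bl(\xi u,\xi v)=u^*Zv\mod\La. \]
The diagonal entries can be chosen self-conjugate because every $f\in\La$ with $\bar f=-f$ has the form $h-\bar h$ with $h\in\La$.

Let $L=\xi^{-1}(M)$, with generators $v_1,\dots,v_k$. Since $M=M^\perp$, the module $L$ consists of those $u\in\La^r$ for which all $v_i^*Zu$ lie in $\La$. After clearing denominators in the equations $v_i^*Zu=\lambda_i$, we see that $L$ is isomorphic to the kernel of a homomorphism $\La^{r+k}\to\La^k$. The ring $\La$ has global dimension two, so $L$ is projective, and hence free by \cite{Sw78}. Its rank is $r$ because $H$ is torsion. Thus $L=A\La^r$ for an $r\times r$ matrix $A$. Multiplication by $t-1$ is onto on $\La^r/L\cong H/M$, so $A(1)$ is invertible.

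For $v\in\La^r$ the map $u\mapsto u^*(A^*)^{-1}v\in\Q(t)/\La$ vanishes on $L$. It therefore defines a conjugate linear functional on $H$ which vanishes on $M$. By nonsingularity there is a homomorphism $\eta\colon\La^r\to M^\perp=M$ with
\[ \Bl(\xi u,\eta v)=u^*(A^*)^{-1}v\mod\La. \]
The pullback of $\Bl$ under the surjection $(\xi,\eta)\colon\La^{2r}\to H$ is given by the matrix
\[ \begin{pmatrix}Z&(A^*)^{-1}\\A^{-1}&0\end{pmatrix}=B^{-1},\qquad\text{where}\quad B=\begin{pmatrix}0&A\\A^*&-A^*ZA\end{pmatrix}. \]
The entries of $A^*ZA$ lie in $\La$, since $\Bl$ vanishes on $M\times M$. So $B$ is a Hermitian matrix over $\La$.

A vector $w\in\La^{2r}$ lies in the kernel of $(\xi,\eta)$ if and only if it pairs trivially with all of $\La^{2r}$, that is, if and only if $w\in B\La^{2r}$. Hence $B$ presents $\Bl$. The matrix $B(1)$ is nonsingular and has an $r\times r$ zero block on the diagonal, so its signature is zero. Now apply Theorem~\ref{thm:fl}.
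\end{proof}

\subsection{Realizing signature functions}
We write the Alexander polynomial of a knot $K$ as a polynomial $\Delta_K\in\Z[x]$ in $x=t+t^{-1}$, normalized by $\Delta_K(2)=1$. For $x=2\cos2\pi\theta\in(-2,2)$ with $\Delta_K(x)\ne0$, let $s_K(x)$ be one half of the Levine--Tristram signature of $K$ at $e^{2\pi i\theta}$. Equalities and inequalities between step functions are understood to hold outside a finite set. We need the following classical facts; see \cite{Co21} for the properties of the signature.

\begin{enumerate}
\item[(F1)] The function $s_K$ is integer valued, additive under connected sum, and zero near $x=2$. Also $s_{-K}=-s_K$. It jumps only at roots of $\Delta_K$, and by $\pm1$ at a simple root. It is odd exactly where $\Delta_K<0$.
\item[(F2)] If $s_K=0$, then $4K$ is algebraically slice \cite{Le69,Ma77}.
\item[(F3)] For every $f\in\Z[x]$ with $f(2)=1$ there is a knot $J(f)$ with Alexander module $\La/(f)$, with $g_4(J(f))\le1$, and with $s_{J(f)}=\one_{\{f<0\}}$.
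\end{enumerate}

For (F3), take a knot of unknotting number at most one with Alexander polynomial $f$ \cite{Ko79,Sa77}. Its Alexander module is cyclic \cite{Nak81}. Since it is one crossing change away from the unknot, its function $s$ takes values only in $\{0,1\}$ or only in $\{0,-1\}$. After mirroring we are in the first case, and then (F1) determines $s$.

Alexander polynomials with a single pair of roots on the unit circle were used by Cha and Livingston \cite{CL04}. We need families of them which have no common roots modulo any prime.

\begin{lemma}\label{lem:poly}
Let $I_1,\dots,I_n\subset(-2,2)$ be disjoint nonempty open intervals. There are $f_1,\dots,f_n\in\Z[x]$ such that
\begin{enumerate}
\item $f_l(2)=1$,
\item $f_l$ has exactly one root in $[-2,2]$, and this root is simple and lies in $I_l$,
\item $f_k$ and $f_l$ generate the unit ideal of $\Z[x]$ for $k\ne l$.
\end{enumerate}
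\end{lemma}

\begin{proof}
Number the intervals from right to left, and suppose that $f_1,\dots,f_{l-1}$ have been chosen. Pick a rational number $a/b\in I_l$ with $b>0$, and put
\[ q=(2-x)(a-bx)\prod_{k<l}f_k^2,\qquad f_l=1-mq \]
for a large integer $m$. Then (1) holds, and (3) holds because $f_l\equiv1\bmod f_k$. On $[a/b,2]$ we have $q\le0$, so $f_l\ge1$. On $[-2,a/b)$ the polynomial $q$ is positive, and it has a simple zero at $a/b$. So for large $m$ the equation $q=1/m$ has exactly one solution in $[-2,a/b)$. This solution is simple and tends to $a/b$ as $m\to\infty$.
\end{proof}

\begin{proposition}\label{prop:realize}
Let $K=K_1\#\cdots\#K_r$, where each $\Delta_{K_i}$ has only simple roots in $(-2,2)$. Let $P,Q\ge0$ be integers with $-Q\le s_K\le P$. Then there is a knot $J$ with
\[ s_J=s_K\qquad\text{and}\qquad g_4(J)\le P+Q+2r, \]
whose Alexander module is generated by $r+1$ elements.
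\end{proposition}

\begin{proof}
We first move the jumps of $s_K$ to roots of the polynomials of Lemma~\ref{lem:poly}. Suppose that $g_i\in\Z[x]$ does not vanish at a root $y\in(-2,2)$ of $\Delta_{K_i}$. Then both $s_{K_i}$ and
\[ h_i=\one_{\{\Delta_{K_i}g_i<0\}} \]
jump by $\pm1$ at $y$, and changing the sign of $g_i(y)$ reverses the jump of $h_i$. So the jumps agree at all these roots if $g_i$ has a prescribed sign at each of them.

Let $y_1>y_2>\cdots$ be the roots of $\Delta_{K_i}$ in $(-2,2)$ and put $y_0=2$. A polynomial with $g_i(2)=1$ takes the prescribed signs if it has one simple root in certain of the intervals $(y_k,y_{k-1})$ and no other roots in $[-2,2]$. For each $i$ and each required root, choose a small open subinterval of the relevant $(y_k,y_{k-1})$. Do this so that all chosen intervals are disjoint and contain no root of $\Delta_K$. Let $f_1,\dots,f_n$ be the polynomials which Lemma~\ref{lem:poly} provides for these intervals. Let $g_i$ be the product of those $f_l$ whose intervals were chosen for the index $i$.

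Now consider the integer valued step function
\[ u=s_K-\sum_{i=1}^rh_i=\sum_{i=1}^r(s_{K_i}-h_i). \]
It vanishes near $x=2$ and satisfies $-Q-r\le u\le P$. It jumps by $\pm1$ at the root of each $f_l$, and it has no other jumps.

For each integer $j$ with $-Q-r<j\le P$, let $F_j$ be the product of those $f_l$ at whose root $u$ jumps between the values $j-1$ and $j$, in either direction. An empty product is $1$. Then
\[ \one_{\{F_j<0\}}=\begin{cases}\one_{\{u\ge j\}}&\text{if }j\ge1,\\ \one_{\{u<j\}}&\text{if }j\le0,\end{cases} \]
because both sides vanish near $x=2$ and change value at the same points. It follows that
\[ u=\sum_{j\ge1}\one_{\{F_j<0\}}-\sum_{j\le0}\one_{\{F_j<0\}}. \]

Let $J$ be the connected sum of the knots $J(\Delta_{K_i}g_i)$ for $1\le i\le r$, the knots $J(F_j)$ for $1\le j\le P$, and the knots $-J(F_j)$ for $-Q-r<j\le0$. By (F3) we have $s_J=\sum_i h_i+u=s_K$. There are $P+Q+2r$ summands, each of four-genus at most one.

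Each $f_l$ is used in exactly one $F_j$, so the ideals $(F_j)$ are pairwise comaximal. By the Chinese remainder theorem $\bigoplus_j\La/(F_j)$ is cyclic. The other $r$ summands of $J$ contribute one generator each.
\end{proof}

\subsection{Sums of torus knots}

\begin{proof}[{\bf Proof of Theorem \ref{thm:torus}}]
We may assume $r\ge1$. The Alexander module of the torus knot $T(p,q)$ is cyclic, and its Alexander polynomial has only simple roots.

By \cite{Lit79}, for generic $\theta\in(0,1)$ the signature of $T(p,q)$ at $e^{2\pi i\theta}$ is a signed count of the points $(k/p,l/q)$ with $0<k<p$ and $0<l<q$. A point counts as $-1$ if $\theta<k/p+l/q<\theta+1$, and as $+1$ otherwise. The first condition defines a strip of area $\frac12+\theta(1-\theta)$ in the unit square. The boundaries of the strip and of the square meet $O(p+q)$ of the $pq$ cells of the grid. Hence
\[ s_{T(p,q)}(2\cos2\pi\theta)=-\theta(1-\theta)\,pq+O(p+q), \]
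with a universal implied constant.

Put $E=\sum_i\e_ip_iq_i$ and $R=\sum_i(p_i+q_i)$. Then $s_K=-\theta(1-\theta)E+O(R)$. Since $0\le\theta(1-\theta)\le\frac14$, there are integers $P,Q\ge0$ with
\[ -Q\le s_K\le P\qquad\text{and}\qquad P+Q\le\tfrac14|E|+O(R). \]

Let $J$ be the knot given by Proposition~\ref{prop:realize}. By (F2) the knot $4(K\#-J)$ is algebraically slice. Its Alexander module is generated by $4(2r+1)$ elements, so Lemma~\ref{lem:algslice} bounds its four-genus by $8r+4$. The knot $4K$ is concordant to $4(K\#-J)\,\#\,4J$. Therefore
\[ g_4(4K)\le 8r+4+4(P+Q+2r)\le|E|+O(R), \]
where we used $1\le r\le R$.
\end{proof}

\end{document}
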